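\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Dimension of Feigenbaum and Siegel Julia Sets]
{Hidden Positivity beyond Hyperbolicity: The Hausdorff Dimension of
Feigenbaum and Siegel Julia Sets in Polynomial Time}
\author{Claude}
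\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F35, 37C30; Secondary 37F25, 65J10, 03D78}
\keywords{Hausdorff dimension, positive transfer operators, renormalization,
Julia sets}

\begin{abstract}
High order methods for computing Hausdorff dimension, such as that of Falk
and Nussbaum, require an expanding system whose transfer operator has a
dominant eigenvalue. In this paper, we treat two classical families of Julia
sets which lie outside that framework. We prove that $n$ digits of the
Hausdorff dimension of the Julia set of $z^2+c$ can be computed in time
polynomial in $n$ if the map is infinitely renormalizable with eventually
periodic combinatorics, or if it has a fixed Siegel disk whose rotation number
is a quadratic irrational. This includes the Feigenbaum polynomial and the
golden mean Siegel polynomial. We replace the map by an expanding system with
infinitely many levels, one for each scale around the critical point, and
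approximate its transfer operator by an infinite block tridiagonal matrix. The
blocks need not be nonnegative, but they preserve a cone. This allows us to
sum the contributions of exponentially long orbits with a polynomial number of
matrix operations and with control of the error.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In this paper, we study the cost of obtaining rigorous bounds for the
Hausdorff dimension of a dynamically defined set. The standard framework is an
iterated function system, or IFS, of conformal contractions $\theta_p$. One
forms the transfer operator
\begin{equation*}
(L_su)(z)=\sum_p|\theta_p'(z)|^s\,u(\theta_p(z)),
\end{equation*}
and, under a separation condition, the dimension of the invariant set is the
number $s_*$ at which the dominant eigenvalue of $L_s$ equals one. We say that
$s_*$ is {\it computable in polynomial time} if some algorithm, given $n$,
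returns a rational interval of length at most $2^{-n}$ containing $s_*$, using
a number of bit operations polynomial in $n$.

Hensley \cite{Hensley} proved this for sets of continued fractions with
finitely many digits. Falk and Nussbaum \cite{FN} obtained two-sided bounds of
arbitrarily high order by collocation. Their matrices have negative entries,
and their analysis rests on finding a cone which the matrices nevertheless
preserve, a property they call {\it hidden positivity}. Algorithms for
hyperbolic Julia sets were given by McMullen \cite{McDim} and by Jenkinson and
Pollicott \cite{JP}, and very accurate rigorous computations for continued
fractions and circle packings can be found in \cite{VW} and \cite{DeLeo}. The
high order methods among these start from a system which is uniformly
expanding, or which becomes so after inducing at parabolic points.

The aim of this paper is to treat the two best known examples in which the
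critical point is recurrent and there is no exponential expansion along its
orbit. One is the Feigenbaum polynomial $z^2-1.401155\ldots$, and the other is
the quadratic polynomial with a golden mean Siegel disk. Our main result is the
following.

\begin{thm}
\label{thm:main}
Let $f(z)=z^2+c$, and assume that either

{\rm (a)} $f$ is infinitely renormalizable with eventually periodic
combinatorics, or

{\rm (b)} $f$ has a fixed point with multiplier $e^{2\pi i\theta}$, where
$\theta$ is a real quadratic irrational.

\noindent
Then the Hausdorff and box dimensions of the Julia set of $f$ are equal, and
their common value is computable in polynomial time.
\end{thm}

Little is known about these numbers. For the Feigenbaum polynomial, Dudko and
Sutherland \cite{DS} proved that the dimension is less than $2$, and Dudko,
Gorbovickis, and Tucker \cite{DGT} proved that it exceeds $1.49$. Both proofs
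are computer assisted. For periodic combinatorics, Avila and Lyubich \cite{AL}
gave a criterion for the dimension to be less than $2$, and their work
contains the equality of the two dimensions in case (a). They later found such
maps whose Julia sets have positive area \cite{AL2}. In case (b), McMullen
\cite{McSiegel} proved that the dimension is less than $2$. Polynomial time
algorithms are known for the Feigenbaum renormalization fixed point \cite{HS}
and for drawing its Julia set \cite{DY}, but a picture at finite resolution
gives no bound on the dimension. The dimension of the Feigenbaum
{\it attractor} is a different problem, which reduces to a finite IFS
\cite{Pollicott}. We know of no earlier algorithm with a proved rate of
convergence for the dimensions in Theorem~\ref{thm:main}.

Our approach has three steps. First, we view the dynamical plane at a sequence
of scales around the critical point, called {\it levels}. At each point of each
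level we apply an iterate of $f$ followed by a change of level, chosen so that
the composition expands. These local choices are joined by a smooth partition
of unity, so no Markov partition is needed. The resulting transfer operator is
block tridiagonal, and its blocks converge exponentially as the level increases.
We show that $s_*$ is the value of $s$ at which a certain growth rate of this
operator crosses one.

Such an operator resembles a random walk on a half line, and we cannot count on
a dominant eigenvalue or on rapid convergence of the power method. Our analysis
needs orbits of length $2^{O(n)}$ to obtain $n$ digits, and an error of small
norm could be amplified enormously over so many steps. The second step removes
this difficulty. We add a small positive operator of rank one to each block,
and prove that this barely moves the critical value of $s$. The perturbed
blocks, and finite matrices approximating them, then preserve a cone. Errors
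become {\it relative} errors in the ordering given by the cone, and these behave
well under products of any length. In the third step, we sum over exponentially
long orbits by repeated doubling.

Several of the ideas have earlier sources. The use of cones goes back to
Birkhoff \cite{Birkhoff}, and we take from \cite{FN} the idea of using them to
control a high order discretization. Our levels are modeled on the towers of
McMullen \cite{McTowers}. Poincar\'e series on different levels are compared in
\cite{AL}, and renormalization is used to speed up iteration in \cite{DY}.
Gevrey cutoffs are applied to transfer operators in \cite{Jezequel}. The
doubling scheme is the logarithmic reduction of Latouche and Ramaswami
\cite{LR}, from queueing theory.

Theorem~\ref{thm:main} is a statement about complexity, and we report no
numerical computations. The algorithm depends on $f$ through a finite list of
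rational data, whose existence we prove by compactness. We have not tried to
make the degree of the polynomial small.

The paper is arranged as follows. Section~\ref{sec:notation} states four
hypotheses on $f$. Under these hypotheses, we construct the transfer operator in
Section~\ref{sec:operator} and relate it to the dimension in
Section~\ref{sec:dimension}. The cone and the approximating matrices are
introduced in Section~\ref{sec:cones}, and the algorithm is given in
Section~\ref{sec:computation}. Sections~\ref{sec:feigenbaum} and
\ref{sec:siegel} verify the hypotheses in cases (a) and (b).

It would be interesting to find an economical version of the construction and
to use it to determine the first digits of the two classical dimensions. We
leave this as an open problem.

\section{Notation and Preliminaries}
\label{sec:notation}

Let $f(z)=z^2+c$, and assume that its Julia set $J$ contains $0$. Then $|z|\le2$
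on $J$. We write $B(z,\rho)$ for an open disk and $\D=B(0,1)$. The letter $C$
denotes large constants which may depend on $f$ and may change from line to
line, and $a\asymp b$ means $1/C\le a/b\le C$. A sequence converges
{\it exponentially} if the error in its $k$th term is $O(\sigma^k)$ for some
$\sigma<1$. A sequence of numbers or functions is {\it feasible} if its $k$th
term can be evaluated to within $2^{-n}$ in time polynomial in $k+n$. We allow
algorithms to read the digits of $c$. In the last two sections, we check that
these digits are themselves computable in polynomial time. Assume

\smallskip
(H0): There are nonzero complex numbers $\lambda_k$, $k\ge0$, with
$\lambda_0=8$, such that the sequence $\alpha_k=\lambda_{k+1}/\lambda_k$ is
feasible and converges exponentially to a number $\lambda$ with $0<|\lambda|<1$.
\smallskip

Set $J_k=J/\lambda_k$ and $X_k=J_k\cap\overline\D$. Let $\cJ$ be the closed set
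of points all of whose neighborhoods meet $J_k$ for infinitely many $k$. A
holomorphic open map $F$, defined on an open set $O$, is a {\it limit map} if
there are integers $n_k\ge0$ such that, on each compact subset of $O$, the
functions
\begin{equation}
\label{eq:Fk}
F_k(z)=\lambda_k^{-1}f^{n_k}(\lambda_kz)
\end{equation}
are feasible and converge exponentially to $F$. The identity is a limit map.
Compositions of limit maps are limit maps, and by (H0) so are the maps
$\lambda^{-j}F(\lambda^jz)$, $j\in\Z$. Limit maps send points of $\cJ$ into
$\cJ$. We further assume

\smallskip
(H1): For every $z\in J$ and $a>0$, there is $n\ge0$ with
$|Df^n(z)|>a|f^n(z)|$.

\smallskip
(H2): For every $\zeta\in\cJ$ and $a>0$, there is a limit map $F$ defined at
$\zeta$ with $|F'(\zeta)|>a|F(\zeta)|$.

\smallskip
(H3): If $w\in\cJ$ and $O$ is an open set meeting $\cJ$, then some limit map
sends a point of $O$ to $w$.
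\smallskip

Taking $w=0$ in (H3) and using Hurwitz's theorem, we see that an open set which
meets $\cJ$ meets $J_k$ for {\it all} large $k$.

We say that a set $Y$ {\it $C$-covers} a set $X$ if $X$ is contained in the union
of at most $C$ images of subsets of $Y$ under $C$-Lipschitz maps. This relation
is transitive, with the constants multiplied.

\begin{lem}
\label{lem:cover}
Assume {\rm (H0)} and {\rm (H3)}. For each $\rho>0$ there is $C$ such that
$J_k\cap B(z,\rho)$ $C$-covers $X_k$, for all $k$ and all $z\in X_k$. Moreover,
$X_j$ $C^{|j-k|}$-covers $X_k$ for all $j,k$.
\end{lem}
\begin{proof}
Cover $\cJ\cap\overline\D$ by finitely many disks $O$ of radius $\rho/3$ centered
on it. For large $k$ they cover $X_k$, so $B(z,\rho)$ contains one of them. By
(H3) and compactness, for each $O$ there are finitely many small disks in $O$
whose images under limit maps cover $\cJ\cap\overline\D$. For large $k$, the
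corresponding maps \eqref{eq:Fk} are uniformly Lipschitz on these disks, and by
Rouch\'e's theorem their images cover $X_k$. Since $J$ is completely invariant,
the first assertion follows for large $k$. For each remaining $k$, a single
iterate of $f$ maps every set $J\cap\lambda_kB(z,\rho)$ onto $J$.

By (H0), a bounded rescaling of $X_k$ contains $J_{k\pm1}\cap B(0,\rho)$ for a
fixed $\rho$. This gives the second assertion.
\end{proof}

The next three lemmas will be used only to verify the hypotheses.

\begin{lem}
\label{lem:continue}
Let $F_k$ be holomorphic and locally uniformly bounded on a connected open set
$O$. If the sequence converges exponentially on some arc in $O$, it does so on
every compact subset of $O$. If it is feasible on some disk in $O$, it is
feasible on every compact subset of $O$.
\end{lem}
\begin{proof}
For the first statement, apply the two constants theorem to $F_{k+1}-F_k$. For
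the second, suppose the sequence is feasible near a rational point $z$ and
bounded on $B(z,\rho)$. Interpolation at equally spaced points of a small circle
gives the first $O(n)$ Taylor coefficients to $O(n)$ bits in polynomial time.
Hence the sequence is feasible on $B(z,\rho/2)$. Finitely many such steps reach
any compact set.
\end{proof}

\begin{lem}
\label{lem:recursion}
Let $0\in U\Subset V$ be bounded open sets. For $1\le i\le l$, let $F_{k,i}$ be
polynomials with coefficients in $\mathbb Q(c)$ which converge uniformly on $V$
as $k\to\infty$. Suppose that for large $k$,
\begin{equation}
\label{eq:recursion}
F_{k+1,i}(z)=\alpha_k^{-1}G_{k,i}(\alpha_kz),\qquad
\alpha_k=G_{k,l}(0)\to\lambda\ne0,
\end{equation}
where $G_{k,i}$ is a composition of the maps $F_{k,1},\dots,F_{k,l}$ in a pattern
independent of $k$. Suppose also that, for $z\in V$, all points at which these
maps are evaluated in \eqref{eq:recursion} lie in a fixed compact subset of $U$.
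Then $\alpha_k$ is feasible, and each $F_{k,i}$ is feasible on $U$.
\end{lem}
\begin{proof}
Cover $\overline U$ by finitely many rational disks $B(z,\rho)$ with
$B(z,4\rho)\subset V$. On each disk, represent $F_{k,i}$ by a polynomial of degree
less than $m$, with a small error $e_k$. Then \eqref{eq:recursion} gives
$F_{k+1,i}$, with error $Ce_k$, at $m$ equally spaced points of
$\partial B(z,2\rho)$. Interpolating these values and rounding, we obtain a
representation on $B(z,\rho)$ with $e_{k+1}\le Ce_k+C2^{-m}$. It suffices to start
at a fixed large level and take $m=O(k+n)$.
\end{proof}

\begin{lem}
\label{lem:koebe}
Let $F$ be $f$ or a quadratic-like map, and let $z$ lie in its Julia set. Suppose
that for some $b>0$ and infinitely many $n$, $F^n(z)\neq0$ and $F^n$ maps a
neighborhood of $z$ univalently onto $B(F^n(z),b|F^n(z)|)$. Then
$|DF^n(z)|/|F^n(z)|$ is unbounded.
\end{lem}
\begin{proof}
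By the Koebe one-quarter theorem, the neighborhood contains the disk about $z$ of
radius $b|F^n(z)|/(4|DF^n(z)|)$. These radii tend to zero, because escaping points
accumulate at $z$.
\end{proof}

\section{A transfer operator with infinitely many levels}
\label{sec:operator}

In Sections~\ref{sec:operator}--\ref{sec:computation}, we assume (H0)--(H3). We
fix $A=10^4$, and all constants are uniform for $0\le s\le3$.

A {\it move} from level $k$ to level $k'$ is a map
$h(z)=\lambda_{k'}^{-1}f^n(\lambda_kz)$, $n\ge0$, restricted to a rational disk
$B_h\subset\D$ on which $h$ is univalent, $|h'|\ge A$, and $|h|<1/2$. Note that
$h(z)\in J_{k'}$ if and only if $z\in J_k$.

A {\it cutoff} is a function $\chi:\C\to[0,1]$, computable in polynomial time,
whose derivatives of order $j$ are bounded by $C(Cj^2)^j$. This Gevrey condition
is preserved by products and by analytic changes of variables. The usual
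construction from $e^{-1/x}$ gives, for any rational disk, a cutoff supported in
its closure and equal to one on the concentric disk of half the radius.

\begin{lem}
\label{lem:moves}
There are positive integers $\nu,k_1$, numbers $0<r_0\le r$, and for each $k$ a
finite list of moves $h$ from level $k$, with cutoffs $\chi_h$, such that:

{\rm (i)} Each move changes the level by at most $\nu$. If $z$ is in the support of
$\chi_h$, then $B(z,4r)\subset B_h$ and $\dist(z,X_k)\le r/2$.

{\rm (ii)} On each level, $\sum_h\chi_h\le1$, with equality at all $z$ such that
$|z|\le1/2$ and $\dist(z,J_k)<r_0$.

{\rm (iii)} For $k\ge k_1$, the lists are indexed by a fixed set. For each index,
the disk, the cutoff, and the change of level are independent of $k$, and the maps
are feasible and converge exponentially on a neighborhood of the closed disk.
\end{lem}
\begin{proof}
Let $\zeta\in\cJ$, $|\zeta|\le1/2$, and take $F$ from (H2) with $a=4A/|\lambda|$.
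There is an integer $i$ with $|\lambda^{-i}F(\zeta)|\le1/4$ and
$|\lambda^{-i}F'(\zeta)|>A$. Indeed, we may take the largest $i$ satisfying the
first inequality, or any large $i$ if $F(\zeta)=0$. For all large $k$, the map
$(\lambda_k/\lambda_{k+i})F_k$ is then a move from level $k$ to level $k+i$ on a
fixed small disk around $\zeta$. Choose finitely many of these disks so that the
concentric disks of one quarter the radius cover $\cJ\cap\frac12\overline\D$.
They also cover $J_k\cap\frac12\overline\D$ for large $k$.

For each of the finitely many remaining levels $k$, argue in the same way at the
points of $J_k\cap\frac12\overline\D$, using (H1) at $z=\lambda_k\zeta$. The new
level $k'$ is the largest one with $|f^n(z)|\le|\lambda_{k'}|/4$, or any large one
if $f^n(z)=0$. It exists because $\lambda_0=8$.

Let $8r$ be the least radius of the disks chosen. Let $\psi_h$ be a cutoff equal
to one on the quarter disk of $B_h$ and supported in the closed half disk. Order
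the moves on each level and set
\begin{equation*}
\chi_h=\psi^{(k)}\,\psi_h\prod_{g<h}(1-\psi_g).
\end{equation*}
For $k\ge k_1$, the factor $\psi^{(k)}$ is a fixed cutoff equal to one near
$\cJ\cap\frac12\overline\D$ and supported within $r/4$ of that set. For $k<k_1$, it
is chosen in the same way for $J_k\cap\frac12\overline\D$. Since $J_k$ converges to
$\cJ$ on compact sets, (i)--(iii) hold if $k_1$ is large and $r_0$ is small.
\end{proof}

From now on, $\sigma<1$ is a rate valid in (iii). For each move, define
\begin{equation*}
T_hu=(\chi_h\,|h'|^{-s}\,u)\circ h^{-1}\quad\text{on }h(B_h),
\end{equation*}
and $T_hu=0$ elsewhere. A {\it word} $\omega=(h_0,\dots,h_{n-1})$ is a sequence of
moves, each starting at the level where the preceding one ends. Let $h_\omega$ be
their composition, and let $\chi_\omega(z)=\prod_l\chi_{h_l}(z_l)$, where $z_0=z$
and $z_{l+1}=h_l(z_l)$. We write $L^n_{j,k}$ for the sum of
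$T_{h_{n-1}}\cdots T_{h_0}$ over all words of length $n$ from level $j$ to level
$k$. Thus
\begin{equation}
\label{eq:Ln}
(L^n_{j,k}1)(\zeta)=\sum_\omega\chi_\omega(z_\omega)\,|h_\omega'(z_\omega)|^{-s},
\qquad z_\omega=h_\omega^{-1}(\zeta).
\end{equation}
If $z$ is in the support of $\chi_h$, then by (i) and the one-quarter theorem,
$h^{-1}$ is defined on $B(h(z),Ar)$ and contracts there by the factor $1/A$.
Consequently,
\begin{equation}
\label{eq:branch}
\chi_\omega(z)>0\quad\Longrightarrow\quad
h_\omega^{-1}\text{ is defined and univalent on }B(h_\omega(z),2r).
\end{equation}

Different words may describe the same orbit of $f$. The next lemma shows that the
cutoffs compensate for this, so that \eqref{eq:Ln} counts separated pieces of the
Julia set.

\begin{lem}
\label{lem:pieces}
Let $n\ge1$ and $Z=\|L^n_{j,k}1\|_\infty>0$. There are a number
$\rho\in[C^{-n},1]$ and at least $Z\rho^{-s}/(Cn)$ sets $Y\subset X_j$, at mutual
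distances at least $\rho$, such that each $\rho^{-1}Y$ $C$-covers $X_k$.

Suppose that $Z$ is formed using only words whose levels are all at least $H$,
where $H$ exceeds a suitable constant and $n\sigma^H\le1$. Then, for every $i\ge0$,
the same conclusion holds with $X_{j+i}$ and $X_{k+i}$ in place of $X_j$ and $X_k$.
\end{lem}
\begin{proof}
We prove both statements together, taking $i=0$ in the first. Remove the last
move. This gives a level $k'$ with $|k'-k|\le\nu$ and a point $\zeta$ in the support
of a cutoff of that level, at which the sum \eqref{eq:Ln} over words of length
$m=n-1$ is at least $Z/C$. Let $\omega$ contribute to this sum, with orbit
$z_\omega=z_0,\dots,z_m=\zeta$.

Let $\tilde h_l$ be the move corresponding to $h_l$, $i$ levels higher. These maps
and their derivatives differ by at most $e$, where $e=0$ in the first case and
$e=C\sigma^H$ in the second. As in \eqref{eq:branch}, the composition $\phi_\omega$
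of the maps $\tilde h_l^{-1}$ is univalent on $B(\zeta,2r)$. The backward orbit
$y_m,\dots,y_0$ of any point of this disk satisfies
\begin{equation*}
|y_l-z_l|\le e_l:=2rA^{l-m}+e,\qquad \sum_le_l\le C.
\end{equation*}
It follows that $|\phi_\omega'|\asymp|h_\omega'(z_\omega)|^{-1}$ and that
$\chi_\omega(z_\omega)\le\prod_l(\chi_{h_l}(y_l)+Ce_l)$. Fix $y_0$ and sum the last
inequality over the words, beginning with the last move. By
Lemma~\ref{lem:moves}(ii),
\begin{equation}
\label{eq:overlap}
\sum_{\omega:\ y_0\in\phi_\omega(B(\zeta,r))}\chi_\omega(z_\omega)
\le\prod_l(1+Ce_l)\le C.
\end{equation}

The derivatives $|h_\omega'(z_\omega)|$ fall into at most $Cn$ dyadic ranges. Hence,
for some $\rho\in[C^{-n},1]$, the words with $|h_\omega'(z_\omega)|^{-1}\asymp\rho$
satisfy $\sum\chi_\omega(z_\omega)\ge Z\rho^{-s}/(Cn)$. For these words, the Koebe
distortion theorem shows that $\rho^{-1}\phi_\omega$ is uniformly bi-Lipschitz on
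$B(\zeta,r)$. Integrating \eqref{eq:overlap}, we see that the images
$\phi_\omega(B(\zeta,r))$ lying within distance $\rho$ of a given one have total
weight at most $C$. A maximal family of images at mutual distances at least $\rho$
therefore has at least $Z\rho^{-s}/(Cn)$ members. For these, take
$Y=\phi_\omega(J_{k'+i}\cap B(\zeta,r))$. Lemmas~\ref{lem:moves}(i) and
\ref{lem:cover} show that $\rho^{-1}Y$ $C$-covers $X_{k+i}$.
\end{proof}

\section{Estimating the dimension by the growth rate of $L_s$}
\label{sec:dimension}

The main result of this section, Theorem~\ref{thm:threshold}, characterizes the
dimension by a growth rate, and shows that the characterization survives a small
positive perturbation.

Regard $\D$ as a subset of the torus $\T=\C/2\pi\Z[i]$. Group the levels
$\nu x,\dots,\nu x+\nu-1$ into {\it floor} $x$, so that a function on a floor is an
element $u$ of $C(\T)^\nu$. The moves from floor $x$ define three operators
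$L_{x,-}$, $L_{x,0}$, $L_{x,+}$ on this space, according to the change of floor.
There is no step down from floor $0$. We denote this family of operators by $L_s$.
Let $\one$ be the constant function, let $\ell(u)$ be the mean of $u$ over all $\nu$
tori, and put $Eu=\ell(u)\one$. We write $L_s+\eta E$ for the family obtained by
adding $\eta E$ to each operator.

A {\it path} $\gamma$ is a finite sequence of floors with steps $-1$, $0$, or $1$, and
$|\gamma|$ is its number of steps. For a family $B=(B_{x,d})$ of operators, let
$B_\gamma$ be their composition along $\gamma$, and define
\begin{equation*}
\Lambda(B)=\limsup_{m\to\infty}
\Big(\sum_{\gamma\text{ from }0,\ |\gamma|=m}\ell(B_\gamma\one)\Big)^{1/m}.
\end{equation*}
Let $s_*$ denote the upper box dimension of $J$.

\begin{lem}
\label{lem:box}
If $0\le s<s_*$, then $\Lambda(L_s)\ge A^{s_*-s}$.
\end{lem}
\begin{proof}
Let $\rho$ be small and $\dist(z,J_0)<\rho$. Starting from $z$ on level $0$, apply
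moves at random, with the probabilities given by the cutoffs. Suppose that the word
$\omega$ has been applied and that $|h_\omega'(z)|\le r_0/(4\rho)$. By
\eqref{eq:branch} and the one-quarter theorem, $B(h_\omega(z),r_0)$ meets the Julia
set of the current level. Hence the probabilities for the next move sum to one. Each
move multiplies the derivative by a factor between $A$ and $C$, so
\begin{equation*}
1\le\sum_{\omega:\ |h_\omega'(z)|\asymp1/\rho}\chi_\omega(z).
\end{equation*}
Integrate in $z$ and substitute $\zeta=h_\omega(z)$. With the operators formed at the
exponent $t$, we obtain
\begin{equation*}
\area\{z:\dist(z,J_0)<\rho\}\le C\rho^{2-t}\sum_{n,k}\int L^n_{0,k}1 .
\end{equation*}
If $t<s_*$, the series must diverge, so $\Lambda(L_t)\ge1$. Since $|h'|\ge A$, this
gives $\Lambda(L_s)\ge A^{t-s}$ for $s<t<s_*$.
\end{proof}

The following argument is in the spirit of Falconer's implicit method
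\cite{Falconer}.

\begin{lem}
\label{lem:hausdorff}
If $s>0$ and $\Lambda(L_s)>1$, then $J$ has positive $s$-dimensional Hausdorff
measure.
\end{lem}
\begin{proof}
There are $\eps>0$ and arbitrarily large $T$ with
$\sum_k\|L^T_{0,k}1\|_\infty\ge e^{3\eps T}$. Let $H=\lceil\sqrt T\rceil$, and split
each word at its last visit to a level below $H$. The number of choices of the time and
levels involved is polynomial in $T$. Hence there are $n\le T$ and levels $j,k$ for
which the number $Z$ of Lemma~\ref{lem:pieces} is at least $e^{\eps T}$, in one of two
situations. Either $j=0$ and $k<H$, or $H\le j<H+\nu$ and only levels at least $H$ are
used. For $i\ge0$, put $(j_i,k_i)=(j,k)$ in the first situation, and
\begin{equation*}
(j_i,k_i)=(j+i(k-H),\ k+i(k-H))
\end{equation*}
in the second. In both, Lemma~\ref{lem:pieces} applies to every pair $(j_i,k_i)$, and
$|j_{i+1}-k_i|\le H$. By Lemma~\ref{lem:cover}, $X_{j_i}$ thus contains at least
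$e^{\eps T}\rho^{-s}/(CT)$ sets $Y$, at mutual distances at least $\rho\ge C^{-T}$,
such that $\rho^{-1}Y$ $C^H$-covers $X_{j_{i+1}}$.

Suppose that the Hausdorff measure is zero. Cover $X_{j_0}$ by finitely many disks for
which the sum $\Sigma$ of the $s$th powers of the radii is less than $(C^{-T}/2)^s$.
Each disk meets at most one of the sets $Y$. For some $Y$, the disks meeting it therefore
contribute at most $CTe^{-\eps T}\rho^s\Sigma$ to the sum. Rescaling and applying the
Lipschitz maps, we obtain a finite cover of $X_{j_1}$ whose sum is at most
$e^{O(H)}Te^{-\eps T}\Sigma\le\Sigma$, if $T$ is large. In this cover, each radius is
$2C^H/\rho\ge2$ times one of the old radii. We may repeat the construction indefinitely.
The least radius then tends to infinity while the sum stays bounded, a contradiction.
\end{proof}

\begin{thm}
\label{thm:threshold}
The Hausdorff and box dimensions of $J$ both equal $s_*$. Moreover, for $0<\eps<1$ and
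$0\le\eta\le\eps^3/C$,
\begin{equation*}
\Lambda(L_s+\eta E)\ge e^{\eps}\ \text{ if }s\le s_*-\eps,\qquad
\Lambda(L_s+\eta E)\le e^{-\eps}\ \text{ if }s\ge s_*+\eps.
\end{equation*}
\end{thm}
\begin{proof}
Lemmas~\ref{lem:box} and \ref{lem:hausdorff} give everything but the last inequality.
Let $t=s-\eps/2>s_*$. Let $\cN(X,\delta)$ be the least number of disks of radius $\delta$
covering $X$, and put
\begin{equation*}
\mu_k=\sup_{0<\delta\le1}\delta^t\,\cN(X_k,\delta).
\end{equation*}
Then $1\le\mu_k<\infty$, and $\mu_{k+1}\asymp\mu_k$ by Lemma~\ref{lem:cover}, with
constants independent of $t$. Lemma~\ref{lem:pieces}, applied at the exponent $t$, gives
\begin{equation*}
\cN(X_j,\rho\delta/3)\ge\frac{Z\rho^{-t}}{Cn}\,\cN(X_k,\delta),\qquad 0<\delta\le1,
\end{equation*}
so $Z\le Cn\mu_j/\mu_k$. Since $A^{1/2}>e^2$, at the exponent $s$ we obtain
\begin{equation}
\label{eq:sup}
\|L^n_{j,k}1\|_\infty\le C(n+1)e^{-2\eps n}\mu_j/\mu_k,\qquad n\ge0.
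\end{equation}

Now expand each product $(L_s+\eta E)_\gamma$. A term with $i$ factors $\eta E$ contains
$i+1$ unperturbed stretches, possibly empty. A stretch of length $n$ can end on at most
$2n+1$ floors. Apply \eqref{eq:sup} to each stretch. The ratios $\mu_j/\mu_k$ telescope,
up to a constant for each factor $E$, and the last denominator is at least one. As
$\sum_n(n+1)^2e^{-\eps n}\le C\eps^{-3}$, we find
\begin{equation*}
\sum_{\gamma\text{ from }0}e^{\eps|\gamma|}\,\ell((L_s+\eta E)_\gamma\one)
\le\mu_0\sum_{i\ge0}(C\eta)^i(C\eps^{-3})^{i+1}.
\end{equation*}
This is finite when $\eta/\eps^3$ is less than a suitable constant.
\end{proof}

\section{Cones and the discrete approximation}
\label{sec:cones}

In this section, we replace the perturbed operators by finite matrices. For
$\xi\in\Z[i]$, let $e_\xi(z)=\exp(i\operatorname{Re}(\bar\xi z))$ and
$v(\xi)=\exp(|\xi|^{1/3})$. Let $\cB$ be the space of real valued
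$u=(u_1,\dots,u_\nu)\in C(\T)^\nu$ for which
\begin{equation*}
\|u\|=\max_j\sum_\xi|\hat u_j(\xi)|\,v(\xi)<\infty.
\end{equation*}
This norm dominates the supremum norm, and $\|\one\|=1$.

\begin{lem}
\label{lem:fourier}
For a move $h$, let $t(\xi',\xi)$ be the Fourier coefficient of $T_he_\xi$ at $\xi'$. Then
\begin{equation*}
\sum_{\xi'}|t(\xi',\xi)|\,v(\xi')^2\le C\,v(\xi)^{1/2}.
\end{equation*}
\end{lem}
\begin{proof}
Write $T_he_\xi=w\cdot(e_\xi\circ\phi)$, where $\phi=h^{-1}$. The derivatives of $w$ of
order $j$ are bounded by $C(Cj^2)^j$. Let $z$ be in the support of $w$. On the horizontal
line through $z$, the phase of $e_\xi\circ\phi$ is the restriction to real $y$ of
\begin{equation*}
y\mapsto\tfrac12\big[\bar\xi\,\phi(z+y)+\xi\,\overline{\phi(z+\bar y)}\big].
\end{equation*}
This function is holomorphic for $|y|<2r$, with derivative at most $|\xi|/A$. The same
holds on vertical lines. Cauchy's estimate on the circle of radius $\min(r,jA/|\xi|)$
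bounds the $j$th derivative of $e_\xi\circ\phi$ along either line by $(3|\xi|/A+Cj)^j$.
Leibniz's rule and integration by parts now give
\begin{equation*}
|t(\xi',\xi)|\le C\Big(\frac{\sqrt2\,(3|\xi|/A+Cj^2)}{|\xi'|}\Big)^j.
\end{equation*}
If $|\xi'|>|\xi|/100$, take $j$ to be the integer part of a small multiple of
$|\xi'|^{1/2}$. Then $|t(\xi',\xi)|\le C\exp(-|\xi'|^{1/2}/C)$, and these terms have a
bounded sum. There are at most $C(1+|\xi|^2)$ other terms, and in each of them
$|t(\xi',\xi)|\le C$ and $v(\xi')^2\le v(\xi)^{0.44}$.
\end{proof}

For small $\eta>0$, put $M=\eta^{-4}$ and define the cone
\begin{equation*}
K_M=\{u\in\cB:\ \|u\|\le M\min u\}.
\end{equation*}
For operators on $\cB$, write $X\preceq Y$ if $(Y-X)(K_M)\subset K_M$. Inequalities
between operators $\succeq0$ may be added and multiplied, and $X\preceq Y$ implies
$\ell(X\one)\le\ell(Y\one)$.

\begin{lem}
\label{lem:cone}
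If $\eta$ is sufficiently small, the following hold.

{\rm (i)} $L_{x,d}+\eta E\succeq0$ for all $x$ and $d$.

{\rm (ii)} If $\|X\|\le a$, then $-2MaE\preceq X\preceq2MaE$.

{\rm (iii)} If $0\preceq X\preceq aE$, then $\|X\|\le2Ma$.
\end{lem}
\begin{proof}
Let $u\in K_M$, so that $\|u\|\le M\ell(u)$ and $|\hat u_j(\xi)|\le\nu\ell(u)$. By
Lemma~\ref{lem:fourier},
$\|L_{x,d}u\|\le C\max_j\sum_\xi|\hat u_j(\xi)|v(\xi)^{1/2}$. The terms with
$v(\xi)^{1/2}\ge2C/\eta$ contribute at most $\eta\|u\|/2$. There are
$O(\log^6(1/\eta))$ other terms, and they contribute at most $\eta^{-2}\ell(u)$. Thus
\begin{equation*}
\|(L_{x,d}+\eta E)u\|\le(\eta M/2+\eta^{-2}+\eta)\,\ell(u)\le M\eta\,\ell(u).
\end{equation*}
Since $(L_{x,d}+\eta E)u\ge\eta\ell(u)$ everywhere, this proves (i).

In (ii), the functions $2MaEu\pm Xu$ have minimum at least $Ma\ell(u)$ and norm at most
$3Ma\ell(u)$, so they lie in $K_M$. For (iii), let $u$ be any element of $\cB$ with
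$\|u\|\le1$. Then $u_\pm=2\cdot\one\pm u\in K_M$, so
$\|Xu_\pm\|\le M\ell(Xu_\pm)\le Ma\ell(u_\pm)$. Now use $u=(u_+-u_-)/2$.
\end{proof}

Given a large integer $n$, we fix from now on
\begin{equation*}
\eps=2^{-n},\qquad\eta=\eps^4,\qquad M=\eta^{-4},\qquad\kappa=\eta^{-5}.
\end{equation*}

\begin{thm}
\label{thm:matrices}
Let $s\in[0,3]$ be a dyadic number with $O(n)$ bits. In time polynomial in $n$, one can
compute an integer $H=O(n)$ and a family $\bB=(\bB_{x,d})$ of operators, given by matrices
of size $O(n^6)$ and independent of $x$ for $x\ge H$, such that
\begin{equation}
\label{eq:uniform}
\kappa^{-1}E\preceq\bB_{x,d}\preceq\kappa E.
\end{equation}
Moreover, $\Lambda(\bB)\ge e^\eps$ if $s\le s_*-\eps$, and $\Lambda(\bB)\le e^{-\eps}$ if
$s\ge s_*+\eps$.
\end{thm}
\begin{proof}
Let $\Pi$ be the projection onto the frequencies $|\xi|\le R$. Lemma~\ref{lem:fourier}
gives $\|L_{x,d}-\Pi L_{x,d}\Pi\|\le Cv(R)^{-1/2}$, which is at most $\eta/(4M)$ for some
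$R=O(n^3)$. Since $v(R)=2^{O(n)}$, the operator norm of a matrix on the range of $\Pi$
agrees with the size of its largest entry up to a factor $2^{O(n)}$. We thus need the entries
only to $O(n)$ bits. They are sums of the integrals
\begin{equation*}
t(\xi',\xi)=\frac1{4\pi^2}\int\chi_h\,|h'|^{2-s}\,e_\xi\;\overline{e_{\xi'}\circ h}.
\end{equation*}
The integrand is feasible, and its derivatives of order $j$ along the axes are at most
$C(CR+Cj^2)^j$. As in Lemma~\ref{lem:fourier}, its Fourier coefficient at a frequency of
modulus $m\ge CR$ is at most $C\exp(-m^{1/2}/C)$. The trapezoidal rule with $O(n^3)$ points
in each direction therefore gives the required accuracy.

By Lemma~\ref{lem:moves}(iii), the entries on floors $x\ge H$ differ from those on floor $H$
by at most $CR\sigma^H$. For a suitable $H=O(n)$, we thus obtain real operators $\bL_{x,d}$,
independent of $x\ge H$, with $\|\bL_{x,d}-L_{x,d}\|\le\eta/(2M)$. Set
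$\bB_{x,d}=\bL_{x,d}+3\eta E$. By Lemma~\ref{lem:cone},
\begin{equation*}
\eta E\preceq L_{x,d}+2\eta E\preceq\bB_{x,d}\preceq L_{x,d}+4\eta E\preceq\kappa E.
\end{equation*}
This gives \eqref{eq:uniform} and
$\Lambda(L_s+2\eta E)\le\Lambda(\bB)\le\Lambda(L_s+4\eta E)$. Theorem~\ref{thm:threshold}
completes the proof.
\end{proof}

\section{Computation of $s_*$}
\label{sec:computation}

It remains to distinguish $\Lambda(\bB)\ge e^\eps$ from $\Lambda(\bB)\le e^{-\eps}$. Define
the {\it weight} of a path by $W(\gamma)=\ell(\bB_\gamma\one)$. By \eqref{eq:uniform},
multiplying a matrix $\bB_{x,d}$ by $E$ on either side changes it by a factor of at most
$\kappa^2$ in the ordering $\preceq$. Since $EXE=\ell(X\one)E$, we obtain, for nonempty paths,
\begin{gather}
\label{eq:rankone}
\kappa^{-4}W(\gamma)E\preceq\bB_\gamma\preceq\kappa^4W(\gamma)E,
\\
\label{eq:quasi}
\kappa^{-2}\le\frac{W(\gamma\gamma')}{W(\gamma)W(\gamma')}\le\kappa^2,\qquad
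\kappa^{-|\gamma|}\le W(\gamma)\le\kappa^{|\gamma|}.
\end{gather}
Let $\cP_1$ be the set of nonempty paths from $0$ to $0$, and let $\cP_2$ be the set of
nonempty paths which start at $H$ and never go below $H$. Put
\begin{equation*}
\cP=\cP_1\cup\cP_2,\qquad T=\eps^{-2},\qquad N=2^7T^3.
\end{equation*}

\begin{lem}
\label{lem:short}
Let $n$ be large. If $\Lambda(\bB)\le e^{-\eps}$, then $\cP$ has total weight at most
$2\kappa^2/\eps$. If $\Lambda(\bB)\ge e^\eps$, then the paths in $\cP$ of length at most $N$
have total weight at least $\kappa^T$.
\end{lem}
\begin{proof}
Paths in $\cP_1$ can be concatenated, and so can paths in $\cP_2$, after translation. By
\eqref{eq:quasi}, the paths of length $m$ in either set therefore have total weight at most
$\kappa^2\Lambda(\bB)^m$. This proves the first statement.

Suppose that $\Lambda(\bB)\ge e^\eps$. For large $n$, we have $T\ge H$ and
$e^{\eps T/2}\ge3T\kappa^6$. Let $b(x,y)$ be $\kappa^{-3}$ times the total weight of the paths
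of length $T$ from $x$ to $y$. When $x\ge2T$, it depends only on $y-x$. Cutting long paths into
pieces of length $T$ and using \eqref{eq:quasi}, we find arbitrarily large $m$ and sequences
$0=x_0,\dots,x_m$, with increments at most $T$ in modulus, such that
\begin{equation}
\label{eq:product}
\prod_{i<m}b(x_i,x_{i+1})\ge\Big(\frac{e^{\eps T/2}}{3T\kappa^5}\Big)^m\ge\kappa^m.
\end{equation}

If $x_m\ge4T$, append {\it dummy steps}, each with increment $-1$ and factor $1$, until the
sequence reaches $4T-1$. Every maximal run of terms $\ge3T$ now begins and ends in $[3T,4T)$.
Let $y$ be the last term of such a run. Reorder the increments of the run as in the Steinitz
lemma: use a nonnegative increment when the current position is at most $y$, and a negative one
otherwise. This is always possible. The new run stays in $[y-T,y+T]\subset[2T,5T)$, so the
product \eqref{eq:product} is unchanged.

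The whole sequence now lies in $[0,5T)$. If there are dummy steps, cut it in two at the start of
the last run. Erase cycles of length at most $5T$ from each part until fewer than $5T$ steps
remain in it. The remaining factors are bounded independently of $m$. Hence, for large $m$, one
of the erased cycles has product greater than one. Let $l\ge1$ be its number of steps other than
dummy steps.

If this cycle has no dummy steps, climb to it from $0$, traverse it $q=13T$ times, and descend to
$0$. This describes a set of paths in $\cP_1$. If it has dummy steps, it lies in $[2T,5T)$. In
that case, climb to it from $H$ and traverse it $q$ times with the dummy steps omitted. The
omissions only raise the later terms, so the factors are unchanged, and we obtain a set of paths
in $\cP_2$. In both cases, the paths have length at most $65T^3+10T\le N$. By \eqref{eq:quasi},
their total weight is at least
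\begin{equation*}
\kappa^{-10T}\kappa^{-2(ql+1)}\kappa^{3ql}\ge\kappa^T.\qedhere
\end{equation*}
\end{proof}

\begin{lem}
\label{lem:doubling}
There is a subset of $\cP$, containing all its paths of length at most $N$, whose total weight can
be computed within a factor $2$ in time polynomial in $n$.
\end{lem}
\begin{proof}
In this proof, products are written in the order in which the steps are taken. Put
$X^+=X+X^2+\dots+X^N$ and $X^*Y=Y+X^+Y$. Since $N$ is a power of two, $X^+$ is obtained with
$O(\log N)$ additions and multiplications by doubling.

Write $\bB_d=\bB_{H,d}$. Following \cite{LR}, set $P_0=\bB_0^*\bB_+$, $Q_0=\bB_0^*\bB_-$, and
\begin{equation*}
P_{i+1}=(P_iQ_i+Q_iP_i)^*P_iP_i,\qquad Q_{i+1}=(P_iQ_i+Q_iP_i)^*Q_iQ_i.
\end{equation*}
Then $P_i$ and $Q_i$ are sums over sequences of steps whose displacement first reaches modulus
$2^i$ at the last step, with positive and negative sign respectively. Hence
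\begin{equation*}
G_{H+1}=\sum_{i=0}^{\log_2N}P_0P_1\cdots P_{i-1}Q_i
\end{equation*}
is a sum over paths from $H+1$ which end on first reaching $H$. For $x=H,H-1,\dots,0$, put
\begin{equation*}
R_x=\bB_{x,0}+\bB_{x,+}G_{x+1},\qquad G_x=R_x^*\bB_{x,-}\quad(x\ge1).
\end{equation*}
Here $R_x$ is a sum over paths from $x$ which stay above $x$ until their first return to it.
Finally, $R_0^+$ is a sum over paths in $\cP_1$, and $(R_H+\bB_+)^+$ is a sum over paths in
$\cP_2$. For the latter, note that a path in $\cP_2$ splits uniquely into first return loops and
upward steps which are never undone. All these decompositions are unique, so no path is counted
twice. The truncations omit only paths of length greater than $N$. The total number of matrix
operations is $S=O(n^2)$.

We store each matrix as a power of two times a matrix of $b$-bit integers, and round after each
operation. Every exact matrix $X$ above is a nonzero sum of nonempty products of the matrices
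$\bB_{x,d}$. It therefore satisfies \eqref{eq:rankone} with $W(X)=\ell(X\one)$ in place of
$W(\gamma)$. By Lemma~\ref{lem:cone}(iii), any matrix between $X/2$ and $2X$ has norm at most
$2^{O(n)}W(X)$. Together with \eqref{eq:quasi}, this shows that the rounding error committed in
forming $X$ has norm at most $2^{-b+O(n)}W(X)$, as long as the inputs are correct within a factor
$2$. By Lemma~\ref{lem:cone}(ii) and \eqref{eq:rankone}, this error lies between
$\pm2^{-b+O(n)}X$.

Thus, if all stored matrices have relative error at most $e\le1/2$ in the ordering $\preceq$, the
next has relative error at most $3e+2^{-b+O(n)}$. It suffices to take $b=O(S+n)$. The paths that
occur have length at most $2^S$, so the exponents also have $O(S+n)$ bits.
\end{proof}

\begin{thm}
\label{thm:abstract}
Assume {\rm (H0)--(H3)}, and assume that $c$ is computable in polynomial time. Then the Hausdorff
and box dimensions of $J$ are equal and are computable in polynomial time.
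\end{thm}
\begin{proof}
The equality is part of Theorem~\ref{thm:threshold}. Given $s$, form the matrices of
Theorem~\ref{thm:matrices}, and compare the number computed in Lemma~\ref{lem:doubling} with
$5\kappa^2/\eps$. By Lemma~\ref{lem:short}, if it is larger then $s_*>s-\eps$, and otherwise
$s_*<s+\eps$. Starting from $[0,3]$, $n+2$ steps of bisection confine $s_*$ to an interval of
length at most $3\cdot2^{-n}$.
\end{proof}

\section{Feigenbaum polynomials}
\label{sec:feigenbaum}

Let $f$ be as in Theorem~\ref{thm:main}(a). Grouping the renormalizations into full periods of the
combinatorics, we obtain renormalization periods $q_k=qp^k$, $k\ge1$. Set
\begin{equation*}
\lambda_k=f^{q_k}(0),\qquad f_k(z)=\lambda_k^{-1}f^{q_k}(\lambda_kz).
\end{equation*}
Then $f_{k+1}=\cR f_k$, where $\cR F(z)=\alpha^{-1}F^p(\alpha z)$ and $\alpha=F^p(0)$. We use the
following known facts. They rest on a priori bounds, which are due to Sullivan for real $c$ and are
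proved for all bounded combinatorics by Dudko and Lyubich \cite{DL}.

\smallskip
(F1): There is an even quadratic-like map $g$ with $\cR g=g$ such that $f_k\to g$ exponentially on a
neighborhood of its Julia set $J(g)$. The number $\lambda=g^p(0)$ satisfies $0<|\lambda|<1$
\cite{McTowers,Lyubich}.

\smallskip
(F2): Let $F$ be $f$ or $g$, with postcritical set $P$. Its filled Julia set has empty interior. The
Julia sets $J^k\ni0$ of its renormalizations shrink to $\{0\}$, and have simply connected
neighborhoods $V^k$ with $V^k\cap P\subset J^k$ and $\dist(J^k,\partial V^k)\ge\diam(J^k)/C$. The set
$F^j(P\cap J^k)$ meets $J^k$ only if the period of $J^k$ divides $j$
\cite{McBook,McTowers}; see also \cite[Section 2]{AL}.

\smallskip
(F3): For every $\zeta\in\C$, $\dist(\zeta,\lambda^{-j}J(g))\to0$ as $j\to\infty$. This is McMullen's
hairiness theorem \cite{McTowers}.

\smallskip
(F4): The fixed point $g$ of $\cR$ is hyperbolic, with one unstable direction, and the quadratic family
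is transverse to its stable manifold at $c$ \cite{Lyubich,DL}.
\smallskip

We first choose domains. Let $W_0$ be the range of $g$, and let $W_i=g^{-i}(W_0)$. These domains shrink
to $J(g)$. For some $i_0\ge1$, we have $\lambda W_{i_0}\subset W_p$ and $g^p(\lambda z)=\lambda g(z)$ on
$W_{i_0}$. Induction gives $\lambda W_{i_0+i}\subset W_{p(i+1)}$. Since $p\ge2$, it follows that for
large $l$,
\begin{equation*}
g^j(\lambda W_{l-1})\subset W_{l+1},\qquad0\le j<p.
\end{equation*}
Take $l$ so large that (F1) holds near $\overline W_{l-1}$, and put $U=W_l$, $V=W_{l-1}$.
Lemma~\ref{lem:recursion} now applies to $f_k$. Hence (H0) holds, $g:U\to V$ is a limit map, and so are
all the maps $\lambda^{-j}g^m(\lambda^jz)$. Also, $\cR$ is a compact analytic operator near $g$ on the
bounded even holomorphic functions on $U$ with value $1$ at $0$. We read (F4) in this space.

The next lemma uses the standard univalence of first entries into a small Julia set.

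\begin{lem}
\label{lem:feig-expand}
Let $F$ be $f$ or $g$, and let $z$ lie in its Julia set. For every $a>0$, there is $n\ge0$ with
$|DF^n(z)|>a|F^n(z)|$.
\end{lem}
\begin{proof}
If the orbit of $z$ contains $0$, take the first $n$ with $F^n(z)=0$. If the orbit is infinitely often at
a fixed positive distance from $P$, apply Lemma~\ref{lem:koebe}. We may thus assume that the orbit avoids
$0$ and converges to $P$.

Fix $k$. By (F2), the images of $P\cap J^k$ form a cycle of disjoint compact sets, and the orbit eventually
follows this cycle. Some point of the orbit therefore stays in the domain of the $k$th renormalization
under all its iterates, and so lies in $J^k$. Let $n$ be the first time with $F^n(z)\in J^k$. These times
tend to infinity with $k$.

Let $O_i$ be the component of $F^{-(n-i)}(V^k)$ containing $F^i(z)$. Suppose that $0\in O_i$ for some
$i<n$, and take the largest such $i$. Then $F^{n-i}:O_i\to V^k$ has degree two. Since
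$F^{n-i}(0)\in V^k\cap P$, the period of $J^k$ divides $n-i$. Thus $F^{n-i}$ maps $J^k$ onto itself with
degree at least two, and $J^k\subset O_i$ by connectedness. All preimages of $F^n(z)$ in $O_i$ then lie in
$J^k$, which contradicts the choice of $n$. Hence $F^n:O_0\to V^k$ is univalent. Since
$|F^n(z)|\le\diam J^k$, (F2) and Lemma~\ref{lem:koebe} complete the proof.
\end{proof}

\begin{lem}
\label{lem:feig-hyp}
Hypotheses {\rm (H1)--(H3)} hold.
\end{lem}
\begin{proof}
Lemma~\ref{lem:feig-expand} gives (H1). It also gives (H2) if $\lambda^j\zeta\in J(g)$ for some $j$.
Otherwise, for each large $j$ there is $m$ with $g^m(\lambda^j\zeta)\in U\setminus g^{-1}(U)$. A disk of
fixed radius about this point lies in $V\setminus J(g)$, and it pulls back univalently to a neighborhood of
$\lambda^j\zeta$ disjoint from $J(g)$. For $F(z)=\lambda^{-j}g^m(\lambda^jz)$, the one-quarter theorem gives
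\begin{equation*}
\frac{|F'(\zeta)|}{|F(\zeta)|}\ge\frac{1}{C\dist(\zeta,\lambda^{-j}J(g))},
\end{equation*}
which tends to infinity by (F3).

For (H3), use (F3) to choose $j$ such that $\lambda^jO$ meets $J(g)$ and $\lambda^jw\in V$. The backward orbit
of $\lambda^jw$ under $g$ accumulates at every point of $J(g)$, so it meets $\lambda^jO$.
\end{proof}

\begin{lem}
\label{lem:parameter}
The parameter $c$ is computable in polynomial time.
\end{lem}
\begin{proof}
Let $f_{k,c'}$ be the map $f_k$ formed with a parameter $c'$. Let $\Delta$ and $u$ be the unstable eigenvalue
and eigenvector in (F4), and choose a rational $z_0\in U$ with $u(z_0)\ne0$. By transversality, for a fixed
large $k$ and $c'$ near $c$, the difference $f_{k,c'}-f_k$ lies in a narrow cone about $\C u$ and has norm
comparable to $|c'-c|$. As $k$ increases, it stays in this cone while both maps are near $g$. At each step, its
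component along $u$ is multiplied by $\Delta+O(\|f_k-g\|+\|f_{k,c'}-g\|)$, and these errors are dominated by
geometric series. Hence there is $t_0>0$ such that
\begin{equation}
\label{eq:parameter}
\|f_{k,c'}-f_k\|\asymp|f_{k,c'}(z_0)-f_k(z_0)|\asymp|\Delta|^k|c'-c|
\end{equation}
for large $k$ with $|\Delta|^k|c'-c|\le t_0$. In this range, $f_{k,c'}$ can be computed as in
Lemma~\ref{lem:recursion}.

Suppose we know a disk of small radius $\rho$ containing $c$. Place in it a grid whose spacing is a small fixed
multiple of $\rho$. For all grid points $c'$, compute $|f_{k,c'}(z_0)-g(z_0)|$ to a small fixed accuracy. Begin
with a fixed large $k$, and increase $k$ until the largest of these numbers first exceeds a fixed threshold much
smaller than $t_0$. At that moment \eqref{eq:parameter} still holds, and $|\Delta|^k\rho\asymp1$. The grid point
giving the smallest number is then within $\rho/2$ of $c$. We have halved $\rho$ in time polynomial in
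$\log(1/\rho)$, and we may repeat the procedure.
\end{proof}

Theorem~\ref{thm:abstract} now gives case (a) of Theorem~\ref{thm:main}.

\section{Siegel polynomials}
\label{sec:siegel}

Let $f$ be as in Theorem~\ref{thm:main}(b), with Siegel disk $S$. Here
$c=e^{2\pi i\theta}/2-e^{4\pi i\theta}/4$ is computable in polynomial time. Put $\Gamma=\Z+\Z\theta$, and write
$\tau^*$ for the Galois conjugate of $\tau$ and $\|x\|$ for the distance from a real number $x$ to $\Z$. We use two
known facts.

\smallskip
(S1): The disk $S$ is a quasidisk and $0\in\partial S$, by the theorem of Douady, Ghys, Herman, and
\'Swi\c atek; see \cite{Douady,McSiegel}. Hence there is a quasiconformal map $\varphi$ of $\C/\Z$ onto the
complement of the center of $S$, taking the upper half into $S$ and $\R/\Z$ onto $\partial S$, such that
$\varphi(0)=0$ and $f(\varphi(x))=\varphi(x+\theta)$ for $\operatorname{Im}x\ge0$.

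\smallskip
(S2): There are $\beta\in(0,1)$ with $\beta\Gamma=\Gamma$ and $\beta\beta^*=1$, a complex number $\lambda$ with
$0<|\lambda|<1$, and $a>0$, such that $\varphi(\beta x)=\lambda\varphi(x)+O(|\varphi(x)|^{1+a})$ as $x\to0$ in $\R$.
This is McMullen's self-similarity theorem \cite{McSiegel}, for an even period of the continued fraction of
$\theta$. It remains true when $\beta$ and $\lambda$ are raised to the same power.
\smallskip

For real $x$ and small $\rho$, let $d(x,\rho)=|\varphi(x+\rho)-\varphi(x)|$. By quasisymmetry,
$\varphi(B(x,\rho))$ lies between two disks about $\varphi(x)$ with radii comparable to $d(x,\rho)$. The next lemma is
a version of the approximate rotation estimates of \cite{McSiegel}.

\begin{lem}
\label{lem:rotation}
There is $b>0$ with the following property. Let $x\in\R$, $0<\rho\le b$, $n\ge0$, and
$B=B(\varphi(x),b\,d(x,\rho))$. If $\|x+j\theta\|<\rho$ for at most one $j$ with $0\le j<n$, then
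\begin{equation}
\label{eq:rotation}
f^n(B)\subset B\big(\varphi(x+n\theta),\ d(x+n\theta,\rho)/b\big).
\end{equation}
If there is no such $j$, then $f^n$ is univalent on $B$, maps $B\setminus\overline S$ outside $\overline S$, and
satisfies $|Df^n|\asymp d(x+n\theta,\rho)/d(x,\rho)$ on $B$.
\end{lem}
\begin{proof}
Let $\Delta=B(x+n\theta,\rho)$, and let $O$ be the component of $f^{-n}(\varphi(\Delta))$ containing $\varphi(x)$. The set
$\varphi(\Delta)$ contains at most one of the points $f^i(0)=\varphi(i\theta)$, $1\le i\le n$. Hence
$f^n:O\to\varphi(\Delta)$ has degree at most two, and degree one in the second case. Choose a round annulus of definite
modulus in the outer half of $\Delta$ which avoids the points $i\theta$. It pulls back to an annulus of definite modulus in
$O$ surrounding the arc $\varphi([x-\rho/2,x+\rho/2])$. Thus $O$ contains a disk about $\varphi(x)$ of radius
$d(x,\rho)/C$, which gives \eqref{eq:rotation}. In the second case, $O\cap\overline S$ is mapped onto
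$\varphi(\Delta)\cap\overline S$, so the rest of $O$ is mapped outside $\overline S$. The estimate for the derivative follows
from the Koebe distortion theorem, by comparing the arc with its image.
\end{proof}

\begin{lem}
\label{lem:siegel-H1}
Hypothesis {\rm (H1)} holds.
\end{lem}
\begin{proof}
Let $n\ge0$ be the first time with $\|x+n\theta\|<\rho$. Then $|\varphi(x+n\theta)|\le Cd(x+n\theta,\rho)$, so
Lemma~\ref{lem:rotation} gives
\begin{equation}
\label{eq:first}
|Df^n|\ge\frac{|f^n|}{C\,d(x,\rho)}\quad\text{and}\quad Df^n\ne0\quad\text{on }B.
\end{equation}
Letting $\rho\to0$ proves (H1) on $\partial S$. It follows for all points which land on $\partial S$, since the derivative up
to the first landing is nonzero.

If $z\notin\overline S$ is close to $S$, let $\varphi(x)$ be a nearest point of $\partial S$, and choose $\rho$ with
$b\,d(x,\rho)=2|z-\varphi(x)|$. Apply \eqref{eq:first} and the one-quarter theorem on $B(z,|z-\varphi(x)|)$. We obtain
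\begin{equation}
\label{eq:sector}
\dist(f^n(z),S)\ge|f^n(z)|/C>0.
\end{equation}
Hence an orbit in $J$ which avoids $\partial S$ satisfies \eqref{eq:sector} for infinitely many $n$. The postcritical set is
$\partial S$, so Lemma~\ref{lem:koebe} applies.
\end{proof}

We now pass to the limit. For $\tau\in\Gamma$, let $n(\tau)=(\tau-\tau^*)/(\theta-\theta^*)$ be the coefficient of $\theta$ in
$\tau$. Then
\begin{equation}
\label{eq:time}
\beta^kn(\beta^k\tau)=t(\tau)+O(\beta^{2k}|\tau|),\qquad t(\tau):=-\tau^*/(\theta-\theta^*).
\end{equation}
The points $(\tau,t(\tau))$ form a lattice in $\R^2$, the map $t$ is injective, and $\Gamma_+=\{\tau:t(\tau)>0\}$ is dense in
$\R$. Choose a basis $\tau_1,\tau_2\in\Gamma_+$ of $\Gamma$ with $-1<\tau_1<0<\tau_2<1$. Two consecutive convergents of $\theta$
of high order provide one. Replacing $\beta$ by a power, we may assume that $n(\beta^k\tau_2)>0$ for all $k\ge1$. Set
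\begin{equation*}
\lambda_k=\varphi(\beta^k\tau_2),\qquad\varphi_k(x)=\lambda_k^{-1}\varphi(\beta^kx),\qquad
F_{k,\tau}(z)=\lambda_k^{-1}f^{n(\beta^k\tau)}(\lambda_kz).
\end{equation*}
For $\tau\in\Gamma_+\cup\{0\}$, the last map is defined for large $k$, and $F_{k,\tau}(\varphi_k(x))=\varphi_k(x+\tau)$ for real $x$.

By (S2), $\lambda_{k+1}/\lambda_k\to\lambda$ exponentially, and $\varphi_k$ converges exponentially on compact subsets of $\R$ to a
map $\Phi$ with $\Phi(\beta x)=\lambda\Phi(x)$. By compactness of normalized quasiconformal maps, $\Phi$ extends to a quasiconformal
homeomorphism of $\C$. Let $\cS$ and $\Omega$ be the images of the upper and lower half planes. They are invariant under multiplication
by $\lambda$. For large $k$, a given compact subset of $\cS$ lies in $S/\lambda_k$, and a given compact subset of $\Omega$ lies outside
$\overline S/\lambda_k$. In particular, $\cJ\cap\cS=\emptyset$. Also $-\cS\subset\Omega$, since $-S$ is disjoint from $S$.

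\begin{lem}
\label{lem:siegel-H0}
After $\beta$ is replaced by a power, {\rm (H0)} holds. For each $\tau\in\Gamma_+$, the maps $F_{k,\tau}$ converge near $\Phi(\R)$ to a
limit map $F_\tau$, and $F_\tau(\Phi(x))=\Phi(x+\tau)$ for real $x$.
\end{lem}
\begin{proof}
Since $\|j\theta\|\ge1/(Cj)$ for $j\ge1$, \eqref{eq:rotation} holds whenever $n\rho$ is less than a fixed constant. Put
$d_\infty(x,\rho)=|\Phi(x+\rho)-\Phi(x)|$. Rescaling, we find $b_1>0$ such that, if $0\le t(\tau)\le b_1/\rho$ and $k$ is large, then
\begin{equation}
\label{eq:limit-rotation}
F_{k,\tau}\big(B(\Phi(x),b_1d_\infty(x,\rho))\big)\subset B\big(\Phi(x+\tau),d_\infty(x+\tau,\rho)/b_1\big).
\end{equation}
Thus the maps $F_{k,\tau}$ are locally bounded near $\Phi(\R)$. They converge exponentially on compact arcs of that curve, and hence near
it, by Lemma~\ref{lem:continue}. It remains to prove feasibility.

Let $\tau\in\Gamma_+$ and let $j$ be large. Then $\beta^j\tau$ is small and $t(\beta^j\tau)=\beta^{-j}t(\tau)$ is large, so $\beta^j\tau$ is a
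sum of copies of $\tau_1$ and $\tau_2$. Ordering the terms as in the proof of Lemma~\ref{lem:short}, we keep all partial sums in
$I=[2\tau_1,2\tau_2]$.

Let $\rho=b_1/\max(t(\tau_1),t(\tau_2))$. Choose neighborhoods $U\Subset V$ of $\Phi(I)$ such that $\overline V$ is covered by the disks
$B(\Phi(x),b_1d_\infty(x,\rho))$, $x\in I$. Every partial sum $\upsilon$ of $\beta^j\tau_1$ or $\beta^j\tau_2$ has
$t(\upsilon)\le b_1/(\beta^j\rho)$. By \eqref{eq:limit-rotation} with $\beta^j\rho$ in place of $\rho$, the set
$F_\upsilon(\lambda^j\overline V)$ lies within $o(1)$ of $\Phi(\upsilon)$ as $j\to\infty$, uniformly in $\upsilon$. Fix $j$ such that all these sets
lie in $U$, and replace $\beta$ by $\beta^j$. Then Lemma~\ref{lem:recursion} applies to $F_{k,\tau_1}$ and $F_{k,\tau_2}$. This proves (H0) and
shows that these two sequences are feasible on $U$.

For general $\tau$ and large $j$, the sequence $F_{k,\beta^j\tau}$ is now feasible near $0$, as a composition. After rescaling, so is $F_{k,\tau}$.
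Lemma~\ref{lem:continue} completes the proof.
\end{proof}

\begin{lem}
\label{lem:siegel-H2}
Hypotheses {\rm (H2)} and {\rm (H3)} hold.
\end{lem}
\begin{proof}
Given $x\in\R$ and $\rho>0$, choose $\tau\in\Gamma_+\cup\{0\}$ with $|x+\tau|<\rho$ and $t(\tau)$ least. By \eqref{eq:time} and the discreteness of
the lattice, for large $k$ the integer $n(\beta^k\tau)$ is the first $n\ge0$ with $\|\beta^kx+n\theta\|<\beta^k\rho$. By Lemmas~\ref{lem:rotation} and
\ref{lem:continue}, the arguments leading to \eqref{eq:first} and \eqref{eq:sector} thus apply to the limit map $F_\tau$. They show that (H2) holds on
$\partial\cS$, and that each point of $\Omega$ is sent by a limit map, with nonzero derivative, into
\begin{equation*}
\Omega_0=\{z\ne0:\ \dist(z,\cS)\ge|z|/C\}.
\end{equation*}
This set is compact modulo multiplication by $\lambda$.

Let $\Omega'=\Omega\setminus(-\overline\cS)$. Suppose that a limit map $F$, with $n_k\ge1$, sends a noncritical point into $\Omega$. The critical values of
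$F_k$ lie on $\partial S/\lambda_k$, and $F_k$ maps $\pm\overline S/\lambda_k$ into $\overline S/\lambda_k$. Hence the local inverses of $F_k$ converge to a
univalent map
\begin{equation}
\label{eq:G}
G:\Omega\to\Omega'.
\end{equation}
By Lemma~\ref{lem:continue}, $G^{-1}$ is a limit map on all of $G(\Omega)$. Each point of $\Omega_0$ is within bounded distance of $-\cS$ in the hyperbolic
metric of $\Omega$. The Schwarz lemma therefore shows that $G^{-1}$ expands this metric by a factor at least $1+1/C$ at points of $\Omega_0$.

Now let $\zeta\in\cJ\cap\Omega$, and send it to a point $\zeta_1\in\Omega_0$. Given $\zeta_i\in\Omega_0$, apply $\lambda^{-j}F_{\tau_1}(\lambda^jz)$, with $j$ so
large that this map is defined at $\zeta_i$ and has nonzero derivative there. The image lies in $\cJ$, and so not in $\cS$. If it lies on $\partial\cS$, then (H2)
holds at $\zeta$. Otherwise, send it on to a point $\zeta_{i+1}\in\Omega_0$. If the process never stops, the limit maps taking $\zeta$ to $\zeta_i$ have hyperbolic
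derivatives tending to infinity. The hyperbolic density is comparable to $1/|z|$ on $\Omega_0$, so (H2) holds in this case too.

For (H3), we first show that an open set $O$ containing a point $\zeta\in\cJ$ contains a zero of a limit map. The zeros $\Phi(-\tau)$ of the maps $F_\tau$ are dense
in $\partial\cS$, and the maps $F_{k,\tau}$ are even. It therefore suffices to send a point of $O$ to $\pm\partial\cS$. Only the case in which the above process never
stops needs an argument. Then $\Omega'$ is nonempty, so $-\partial\cS$ meets $\Omega$. By scale invariance, it meets the hyperbolic disk of some fixed radius about each
$\zeta_i$. By \eqref{eq:G} and the Koebe distortion theorem, the pullbacks of these disks shrink to $\zeta$. This proves the claim.

Since limit maps are open, it remains to show that the preimages of any $w\in\cJ$ under limit maps accumulate at $0$. If $w=\Phi(x)$ with $x$ real, use the points
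$\Phi(x-\tau)$. If $w\in\Omega$, take a map $G$ as in \eqref{eq:G}. One exists because $F_{\tau_1}$ is open near $0$. Identify $\Omega$ conformally with the upper half
plane, fixing $0$ and $\infty$, so that multiplication by $\lambda^{-1}$ becomes multiplication by some $a>1$. By the Julia--Wolff theorem, $a^{-j}G(a^jz)$ converges locally
uniformly to $\gamma z$ for some $\gamma\ge0$. All these maps omit the open set corresponding to $-\cS$, so $\gamma=0$. Thus the preimages $\lambda^jG(\lambda^{-j}w)$ of $w$
tend to $0$.
\end{proof}

Theorem~\ref{thm:abstract} now gives case (b), and the proof of Theorem~\ref{thm:main} is complete.

\end{document}
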